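\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The exponent $0.6046$ for sphere packings and spherical codes of small angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every packing of $\R^n$ by equal balls has density at most $2^{-0.6046n}$ when $n$ is large, and we give a corresponding bound for spherical codes of small angle. The linear programming method stops at the exponent $0.6044005\ldots$, and the best previously reported exponent exceeds this limit by about $3\cdot10^{-11}$. Our gain over the limit is $2.3\cdot 10^{-4}$. The main new ingredient is an estimate for quadruple correlations. It shows that, on an explicit arc of the unit circle, the theta series of an arbitrary packing obeys the bound that modularity predicts for an even unimodular lattice.
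\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Spherical codes and packings}
Let $\delta_n$ be the supremum of the densities of packings of $\R^n$ by equal balls. Let $M(n,\theta)$ be the maximal number of points on $S^{n-1}$ with pairwise angles at least $\theta$. Kabatyanskii and Levenshtein~\cite{KL} used Delsarte's linear programming method to prove that, for fixed $0<\theta<\pi/2$,
\begin{equation}\label{KL}
\limsup_{n\to\infty}\frac{\log M(n,\theta)}{n}\le H(\cos\theta):=(1+p)\log(1+p)-p\log p,\qquad p:=\frac{1-\sin\theta}{2\sin\theta}.
\end{equation}
Different angles $\theta<\theta'$ are related by Sidelnikov's inequality~\cite{Sid}
\begin{equation}\label{Sid}
M(n,\theta)\le \frac{M(n+1,\theta')}{\lambda_n(\theta,\theta')},
\end{equation}
where $\lambda_n(\theta,\theta')$ is the normalized measure of a cap of $S^{n-1}$ whose base has radius $\sin(\theta/2)/\sin(\theta'/2)$. The best comparison angle for~\eqref{KL} is $\theta^*=62.997\ldots^\circ$. It gives
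\begin{equation}\label{old}
M(n,\theta)\le \frac{2^{-(0.5990\ldots+o(1))n}}{\sin^n(\theta/2)}\quad(\theta<\theta^*),\qquad \delta_n\le 2^{-(0.5990\ldots+o(1))n}.
\end{equation}
The lower order factors in~\eqref{old} were reduced by Levenshtein~\cite{Lev} and by Cohn--Zhao~\cite{CZ}. Sardari and Zargar~\cite[Theorems 1.1 and 1.2]{SZ} gained a further factor $0.4325$ in both bounds, and Zargar~\cite{Zar} replaced this factor by $1/e+o(1)$.

The exponent was first improved in 2026. OpenAI~\cite[Chapter 1]{OAI} proved the conjecture of~\cite{ACHLT} that the optimal value of the Cohn--Elkies linear program~\cite{CE} is
\[
\Big(\frac{e}{2\pi}\Big)^{n/2+o(n)}=2^{-(0.6044005\ldots+o(1))n}.
\]
Chapter 2 of the same work improved~\eqref{KL}. Salmon~\cite{Sal} then determined the exact exponent of Delsarte's program on the sphere, which approaches $\frac12\log\frac{e}{2\pi\sin^2(\theta/2)}$ for small angles. Further progress therefore requires an argument outside linear programming. Zubrilina~\cite{Zub} found such an argument and proved that $\limsup\delta_n^{1/n}<\sqrt{e/2\pi}$. She reports that a refinement of her proof gives a difference of about $1.4\cdot10^{-11}$ between the two sides.

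\subsection{Main results and general strategy}
We increase this difference to more than $10^{-4}$, with no assumption on the structure of the packing.

\begin{theorem}\label{codes}
For all sufficiently large $n$, independently of $\theta$, and all $0<\theta<\theta^*$,
\[
M(n,\theta)\le \frac{2^{-0.6046n}}{\sin^n(\theta/2)\,\big(1-1.6\sin^2(\theta/2)\big)^{n/2}}.
\]
\end{theorem}

\begin{theorem}\label{packings}
We have
\[
\limsup_{n\to\infty}\delta_n^{1/n}\le e^{-0.00016}\sqrt{\frac{e}{2\pi}}=2^{-0.60463\ldots}.
\]
In particular, $\delta_n\le 2^{-0.6046n}$ for all sufficiently large $n$.
\end{theorem}

Table~\ref{tab} compares Theorem~\ref{packings} with earlier work. For large $n$, it replaces the factor $0.4325$ in the packing bound of~\cite{SZ} by $2^{-0.0055n}$. Theorem~\ref{codes} is of interest only for small angles. It is exponentially stronger than \cite[Theorem 1.1]{SZ} for $\theta\le7.5^\circ$, and its exponent is below $\frac12\log\frac{e}{2\pi\sin^2(\theta/2)}$ for $\theta\le1.5^\circ$. We have not computed how large $n$ must be.

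\begin{table}[h]
\begin{tabular}{l|l|l}
 & bound on $\limsup\delta_n^{1/n}$ & exponent\\ \hline
\cite{KL,Lev,CZ,SZ,Zar} & $0.6601\ldots$ & $0.5990\ldots$\\
Linear programming limit \cite{OAI} & $\sigma_0=0.6577446\ldots$ & $c_0=0.6044005\ldots$\\
Reported in \cite{Zub} & $\sigma_0-1.4\cdot10^{-11}$ & $c_0+3.1\cdot10^{-11}$\\
Theorem \ref{packings} & $0.657639\ldots$ & $0.604631\ldots$
\end{tabular}
\medskip
\caption{Asymptotic upper bounds on sphere packing densities.}\label{tab}
\end{table}

Our starting point is the framework of~\cite{Zub}. There the test function is an integral of complex Gaussians $e^{-\pi w|x|^2}$, where $w$ runs along the boundary of a lens-shaped region with corners $\pm i$. Cancellation in the theta series of the packing allows one to perturb the weight of this integral. The map $w(s)$ and the phase $\Phi_0$ of Section~\ref{test} are, up to normalization, those of~\cite[\S1.2]{Zub}. The idea of obtaining cancellation by taking moments and counting approximate additive relations also appears in that paper. It is applied there at a boundary point very close to a corner, with moments of high order.

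We look for cancellation inside the lens, on the unit circle. There the fourth moment suffices, and it gives the bound $|w\pm i|^{-n/2}$ on arcs of length $38.9^\circ$ starting at the corners (Proposition~\ref{arc}). In proving this, we bound the number of approximate parallelograms in a packing with no exponential loss compared with a lattice. We then cut the lens along the two arcs and write down a perturbation adapted to the cut region. Finally, we do not bound the density directly. We bound a larger quantity $\rho(X)$, which also controls the error terms, so that the resulting inequality can be iterated. The only upper bounds from the literature that we use are~\eqref{KL} and~\eqref{Sid}.

\subsection{Structure of the paper}
Section~\ref{geom} fixes notation and counts points in balls. Section~\ref{test} constructs the test functions. Section~\ref{quad} treats quadruple correlations and proves the cancellation estimate. The theorems are proved in Section~\ref{comp}. Section~\ref{num} lists the main numerical values that are used.

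\section{Geometric estimates}\label{geom}
Throughout, we put
\[
m:=\frac n2,\qquad R:=\frac{\sqrt n}{\pi},\qquad [x]:=\frac{\pi|x|^2}{m},\qquad \kappa:=1.008,\qquad y:=e^{-0.00032}.
\]
Thus $e^{-\pi w|x|^2}=e^{-mw[x]}$, and $|x|=R$ means $[x]=2/\pi$. We write $A\lesssim B$ if $A\le e^{o(n)}B$, where the $o(n)$ is uniform in the point set and in every variable that has not been declared fixed.

A \emph{configuration} is a union $X\subset\R^n$ of $N\ge1$ cosets of a lattice $\Lambda$, in which distinct points are at distance at least $R$. Poisson summation gives, for Schwartz functions $f$,
\[
\frac1N\sum_{x\in X/\Lambda}\sum_{x'\in X}f(x-x')=\int\widehat f\,dS,\qquad
S:=\frac{1}{N\operatorname{covol}\Lambda}\sum_{\xi\in\Lambda^*}\Big|\sum_{x\in X/\Lambda}e^{2\pi i\langle x,\xi\rangle}\Big|^2\delta_\xi .
\]
For $\Re w>0$ define
\begin{equation}\label{B}
B(w):=\frac{w^{-m}}{N}\sum_{x\in X/\Lambda}\ \sum_{x'\in X\setminus\{x\}}e^{-\pi|x-x'|^2/w}=\int e^{-\pi w|\xi|^2}(dS-d\xi),\qquad \rho(X):=\sup_{w>0}B(w).
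\end{equation}
Letting $w\to\infty$ shows that $X$ has at most $\rho(X)$ points per unit volume. Also $\rho(aX)=a^{-n}\rho(X)$ for $a\geq 1$, and the triangle inequality gives
\begin{equation}\label{triv}
|B(w)|\le\Big(\frac{|w|}{\Re w}\Big)^mB\Big(\frac{|w|^2}{\Re w}\Big).
\end{equation}

Let $r_0:=1/\pi$ and $r_1:=1/(0.58\pi)$. Let $\mathcal N(r)$ be the continuous function that vanishes for $r\le r_0$, equals $\log(\kappa er)$ for $r\ge r_1$, and is affine in between. Its slope on $[r_0,r_1]$ is less than $2$.

\begin{lemma}\label{count}
For every configuration $X$, $z\in\R^n$ and $r>0$, we have $\#\{x\in X:[x-z]\le r\}\lesssim e^{m\mathcal N(r)}$.
\end{lemma}
\begin{proof}
We may assume $r\ge r_0$. Lifting the ball to a hemisphere in $\R^{n+1}$ does not decrease distances. Hence the count is at most $M(n+1,\theta)$, where $t:=\cos\theta=1-1/(\pi r)$.

Suppose $r\le r_1$, that is, $t\le0.42$. Since $M$ is monotone in $\theta$ and $H$ is continuous, \eqref{KL} holds uniformly in this range, so the count is $\lesssim e^{2mH(t)}$. Put $L=\log(1+1/p)$. Then $dH/dp=L$, $H\le p(1+L)$ and $tp'(t)/p=(1+\sin\theta)/(1-t^2)$. Therefore
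\begin{equation}\label{mono}
\frac{t(1-t)H'(t)}{H(t)}\ge\frac{1+\sin\theta}{1+t}\cdot\frac{L}{1+L}.
\end{equation}
The right side decreases in $t$ and exceeds $1$ at $t=0.42$. So $(1-t)H(t)/t$ increases on $(0,0.42]$. Since $r-r_0=t/(\pi(1-t))$ and $2H(0.42)<\mathcal N(r_1)$, we get $2H(t)\le\mathcal N(r)$.

For $r>r_1$, apply~\eqref{Sid} with $\cos\theta'=0.42$, and use $\lambda_{n+1}(\theta,\theta')\gtrsim(r_1/r)^m$.
\end{proof}

We call $x$ \emph{near} $z$ if $|x-z|\le R/\sqrt2$, that is, if $[x-z]\le r_0$, and \emph{far} from $z$ otherwise. By Lemma~\ref{count}, the number of near points of $X$ is $\lesssim1$.

\begin{lemma}\label{gauss}
For all $w>0$ and $z\in\R^n$,
\[
\sum_{x\in X\text{ far from }z}e^{-\pi w|x-z|^2}\lesssim(\kappa/w)^m+e^{-mw/\pi}.
\]
If $w\le1$, the sum over all of $X$ is $\lesssim(\kappa/w)^m$. Moreover, $\rho(X)\le2^m$ for large $n$.
\end{lemma}
\begin{proof}
The sum is $\lesssim\int_{r_0}^\infty mw\,e^{m(\mathcal N(r)-wr)}dr$. The range $r\ge r_1$ contributes at most $(\kappa e/mw)^m\Gamma(m+1)\lesssim(\kappa/w)^m$. On $[r_0,r_1]$ the exponent is affine. If $w\le4$, we bound it by its values at the endpoints. If $w>4$, the integral over this range is at most $2e^{-mw/\pi}$. This proves the first claim. The second follows by adding the near points. The third follows from $B(1/w)\lesssim\kappa^m+(we^{-w/\pi})^m\lesssim(\pi/e)^m$.
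\end{proof}

For a function $f$ on $\R^n$, let $Xf(z):=\sum_{x\in X}f(z-x)$. Norms of such functions are taken on $\R^n/\Lambda$ with respect to the measure $dz/N$.

\begin{lemma}\label{fourthirds}
If $f(x)=e^{-3\pi|x|^2/y}$, then $\|Xf\|_{4/3}^{4/3}\lesssim(y/4)^m$.
\end{lemma}
\begin{proof}
Write $Xf=f_1+f_2$, where $f_1(z)$ is the sum over the points near $z$. It has $\lesssim1$ terms, so $f_1^{4/3}\lesssim X(f^{4/3})$, and the latter has integral $(y/4)^m$. Both $\kappa/3$ and $e^{-3/\pi}$ are less than $27/64$, so $f_2\lesssim(27/64)^m$ by Lemma~\ref{gauss}. Hence $f_2^{4/3}\lesssim(3/4)^mXf$, and the right side also has integral $(y/4)^m$.
\end{proof}

\section{New test functions}\label{test}
In this section we bound $B$ on the real axis in terms of its values on a contour. We put
\[
t_0:=1.355,\qquad \zeta_0:=\cosh(\pi t_0),\qquad \eps:=0.000324.
\]
These numbers satisfy $2\eps\zeta_0^2<0.81$.

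\subsection{The unperturbed phase}
On the strip $0\le\Re s\le1$ define holomorphic functions $w$ and $\Phi_0$ by
\[
w(s):=\frac{1-s}{s}\tan\frac{\pi s}{2},\qquad \Phi_0'=-(1-s)\frac{w'}{w},\qquad \Phi_0(0)=-\log\frac\pi2 .
\]
The function $w$ has no zeros, $w(0)=\pi/2$, and $w(1-s)=1/w(s)$. Let $b(t):=t\coth(\pi t/2)$. This function increases for $t\geq0$, and $\frac2\pi\le b(t)\le\frac2\pi(1+t^2)$.

\begin{lemma}\label{phase}
The following hold for real $t$.
\begin{enumerate}
\item $w(it)=(1-it)/b(t)$ and $\Re\Phi_0(it)=\log b(t)$.
\item $w(1+it)=b(t)/(1+it)$ and $\Re\Phi_0(1+it)=\frac12\log(1+t^2)$.
\item As $t=\Im s\to+\infty$, we have $w\to-i$, $\Re w\sim1/t$ and $\Re\Phi_0=\log t+o(1)$, uniformly in $\Re s$.
\item For $t\ge t_0$ we have $w(\frac12+it)=-ie^{i\varphi}$, where $0<\varphi<\pi/2$ and $\cot(\varphi/2)\ge2.83$. Moreover,
\[
D(t):=\Re\Phi_0(\tfrac12+it)+\log\big(2\sin(\varphi/2)\big)\ge\frac{1.62}{\pi}e^{-\pi t}.
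\]
\end{enumerate}
\end{lemma}
\begin{proof}
The formulas for $w$ in (1) and (2) are direct. On the imaginary axis $d\Phi_0=-b\,dw$, so $d\Re\Phi_0=-b\,d(1/b)$, which gives (1). We have $\Phi_0(1-s)=\Phi_0(s)+\log w(s)$, since both sides have the same derivative and agree at $s=1/2$. This gives (2). Part (3) follows from (1) and the estimates $w=-i+i/s+O(e^{-\pi t})$ and $\Phi_0'=1/s+O(te^{-\pi t})$.

For (4), put $q=e^{-\pi t}$. Direct computation gives
\[
\varphi=2\arctan\frac1{2t}-2\arctan q,\qquad \cot\frac\varphi2=\frac{2t+q}{1-2tq},\qquad
-\varphi'=\frac{4}{1+4t^2}\Big(1-\frac{\pi q(1+4t^2)}{2(1+q^2)}\Big).
\]
For $t\ge t_0$, the function $\frac\pi2q(1+4t^2)$ decreases and is less than $0.19$. So $\varphi$ decreases to $0$, and it suffices to check $\cot(\varphi/2)\ge2.83$ at $t_0$. On the line $\Re s=\frac12$ we have $d\Re\Phi_0=-t\,d\varphi$. Therefore
\[
-D'=-\Big(\frac12\cot\frac\varphi2-t\Big)\varphi'=\frac{2q}{1-2tq}\Big(1-\frac{\pi q(1+4t^2)}{2(1+q^2)}\Big)\ge1.62\,q .
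\]
By (3), $D(t)\to0$ as $t\to\infty$, and the claim follows by integration.
\end{proof}

\subsection{The perturbation}
Cut the strip along the two \emph{slits} $\{\frac12+it:|t|\ge t_0\}$. For a small $\beta\geq0$ define
\begin{gather*}
G(\zeta):=\frac{2\zeta}{1+\sqrt{1-\zeta^2/\zeta_0^2}},\qquad h(s):=-\eps s-\frac\eps\pi G(\sin\pi s),\\
\Phi(s):=\Phi_0(s)+h(s)-\beta(1-s)^2.
\end{gather*}
The function $G$ is bounded and holomorphic off the real rays $|\zeta|\ge\zeta_0$. So $\Phi$ is holomorphic on the cut strip, and it extends continuously to each side of each slit. On the two edges of the strip, $G(\sin\pi s)$ is imaginary. On the slits, its real part is $2\zeta_0^2/\cosh\pi t\le4\zeta_0^2e^{-\pi|t|}$. Lemma~\ref{phase} and the inequality $2\eps\zeta_0^2<0.81$ now give
\begin{align}
\Re\Phi(it)&=\log b(t)+\beta(t^2-1),\label{left}\\
\Re\Phi(1+it)&=\tfrac12\log(1+t^2)-\eps+\beta t^2,\label{right}\\
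\Re\Phi(\tfrac12\pm it)&\ge-\log\big(2\sin(\varphi/2)\big)-\eps/2\qquad(t\ge t_0).\label{slit}
\end{align}

\begin{lemma}\label{K}
On $[0,1]$ we have $w'<0$. If $\beta$ is small enough, then $K:=-\Phi'/w'$ satisfies $K'<0$ on $[0,1]$. Also $K(1)=0$ and $k_1:=K(0)=\frac2\pi(1-2\eps+2\beta)$.
\end{lemma}
\begin{proof}
Let $u=\pi s/2$, $\tilde u=\pi/2-u$ and $\ell(u)=1/u-\cot u$. The Taylor coefficients of $\ell$ are nonnegative. We have $w'/w=-\frac\pi2(\ell(u)+\ell(\tilde u))<0$. By the convexity of $\ell$,
\[
\frac{4w''}{\pi^2w}=(\ell(u)+\ell(\tilde u))^2-\ell'(u)+\ell'(\tilde u)\ge\Big(\frac8\pi-2\Big)^2-\Big(1-\frac4{\pi^2}\Big)+\frac13>0 .
\]
Thus $|w'|$ decreases from $\pi/2$ to $2/\pi$.

For $0\le\zeta\le1$ we have $G'(\zeta)=2/(r(1+r))$, where $r^2=1-\zeta^2/\zeta_0^2$. So $G'$ increases, $G'\le r^{-2}<1.001$, and $G'(\zeta)\sqrt{1-\zeta^2}\le1$. It follows that
\[
h'=-\eps\big(1+G'(\sin\pi s)\cos\pi s\big)\le0,\qquad h''\le1.001\pi^2\eps s,\qquad h'(0)=-2\eps,\qquad h'(1)=0 .
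\]
Now $K=s\cot(\pi s/2)+(h'+2\beta(1-s))/|w'|$, which gives the values at the endpoints. For $\beta=0$,
\[
K'\le-\frac{\pi s}{3}+16\eps s+\frac{h'w''}{(w')^2}<0\qquad(0\le s\le1).
\]
By compactness, $K'<0$ remains true for small $\beta$.
\end{proof}

Fix $0<\beta\le10^{-6}$ as in Lemma~\ref{K}, so that $k_1<2/\pi$. By Lemma~\ref{phase}(3), we can then fix $T>t_0$ such that
\begin{equation}\label{top}
\Re w>0\quad\text{and}\quad\Re\Phi\ge\log\frac{|w|}{\Re w}+1\qquad\text{when }|\Im s|=T.
\end{equation}
The part $\mathcal D$ of the cut strip with $|\Im s|\le T$ is simply connected. Let $\mathcal C$ be its boundary without the left edge, oriented from $-iT$ to $iT$. Thus $\mathcal C$ consists of the bottom, the right edge, the top, and both sides of both slits. On $\mathcal C$ we have $\Re w>0$.

Put $P_k(s):=\Phi(s)+kw(s)$. For the rest of this section, $k$ stands for $[\xi]$. Our test functions, on the Fourier side, are the real functions
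\[
F(\xi):=\frac1{2\pi i}\int_{\mathcal C} e^{-mP_k(s)}ds,\qquad F_\sigma(\xi):=\frac1{2\pi i}\int_{\mathcal C}\frac{e^{-mP_k(s)}}{s-\sigma}\,ds\qquad(0<\sigma<1).
\]

\subsection{Sizes and signs}
For $0\le k\le k_1$, let $s_k\in[0,1]$ be the solution of $K(s_k)=k$. Since $P_k'=w'(k-K)$, the point $s_k$ is the unique maximum of $P_k$ on $[0,1]$. Moreover $P_k'(s_k)=0$ and $P_k''(s_k)<0$. With $I:=[1/b(T),\pi/2]$, define
\[
\Psi(k):=\begin{cases}P_k(s_k)&\text{if }0\le k\le k_1,\\ \min_{x\in I}(kx-\log x)-\beta&\text{if }k\ge k_1,\end{cases}
\qquad W(\xi):=e^{-m\Psi(k)}.
\]
The two formulas agree at $k_1$. The function $\Psi$ is convex on $[0,k_1]$, and $\Psi(0)=\max_{[0,1]}\Phi=-\eps$. Taking $x=1$ shows that $\Psi(k)\le k$ for $k\ge k_1$. Hence
\begin{equation}\label{Psi}
\Psi(k)\le\min\big(k,\tfrac32k-\eps\big)\qquad(k\ge0).
\end{equation}
Since $P_k(s_k)\ge P_k(0)$, we also have
\begin{equation}\label{W}
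W(\xi)\le e^{\beta m}\max_{x\in I}x^me^{-\pi x|\xi|^2}\qquad(\xi\in\R^n).
\end{equation}

\begin{lemma}\label{saddle}
We have $|F|\lesssim W$ everywhere. For large $n$, $F$ is positive and $F\gtrsim W$ where $k\le k_1$. For $\sigma$ in a fixed compact subset of $(0,1)$,
\[
\big|F_\sigma(\xi)-e^{-mP_k(\sigma)}\mathbf 1_{k>K(\sigma)}\big|\lesssim W(\xi).
\]
\end{lemma}
\begin{proof}
If $k>k_1$, move $\mathcal C$ to the left edge. There $\Re P_k\ge\Psi(k)$ by~\eqref{left}. The pole at $\sigma$ is crossed, and the claims follow.

Let $k\le k_1$. We claim that there is a path from $s_k$ to $iT$ in the upper half of $\mathcal D$ that starts vertically and, after its initial point, has $\Im s>0$ and $\Re P_k>\Psi(k)$.

We first examine the boundary. On the left edge, $\Re P_k=\log b+k/b+\beta(t^2-1)$ increases strictly with $t$, because $b>k$. On the right edge, the derivative of $\Re P_k$ in $t$ is at least
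\[
\frac{t}{1+t^2}\Big(1-\frac{2kb}{1+t^2}\Big)\ge\frac{t}{1+t^2}\Big(1-\frac{8}{\pi^2}\Big)>0.
\]
On the top, $\Re P_k\ge1>\Psi(k)$ by \eqref{top} and~\eqref{Psi}. On the slit, $\sin\varphi\le0.63$ and $\cos(\varphi/2)\ge0.942$, so~\eqref{slit} gives
\[
\Re P_k\ge k\sin\varphi-\log\sin\varphi+\log\cos(\varphi/2)-\eps\ge0.63k+0.4>k\ge\Psi(k).
\]
If $s_k\in\{0,1\}$, the boundary itself is the required path. Otherwise, since $P_k''(s_k)<0$, a short vertical segment above $s_k$ lies in a component of the set $\{\Re P_k>\Psi(k)\}$ in the upper half of $\mathcal D$. By the maximum principle, this component reaches a boundary point where $\Re P_k>\Psi(k)$. That point is not real, and from it we may follow the boundary to $iT$. This proves the claim.

The same path serves for all nearby values of $k$, after a small horizontal shift of its initial segment. By compactness, we may therefore choose paths of bounded length and a fixed $c>0$ with the following properties. Each starts with the segment $s_k+it$, $0\le t\le c$, on which $\Re P_k\ge\Psi(k)+ct^2$. On the remainder, $\Re P_k-\Psi(k)$ and $\Im s$ are bounded below by a fixed positive number.

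Move $\mathcal C$ to the union of this path and its complex conjugate. Laplace's method gives, uniformly in $k$,
\[
F(\xi)=(1+o(1))\big(2\pi m|P_k''(s_k)|\big)^{-1/2}W(\xi).
\]
For $F_\sigma$, the pole is crossed exactly when $s_k<\sigma$, that is, when $k>K(\sigma)$. If $|s_k-\sigma|\ge1/n$, the remaining integral is $O(nW)$. If $|s_k-\sigma|<1/n$, we indent the path along the circle $|s-\sigma|=2/n$. The integral is again $O(nW)$, and the residue is $O(W)$.
\end{proof}

\subsection{A criterion for bounding $\rho(X)$}
\begin{proposition}\label{criterion}
Fix $d>2/\pi$. Let $X$ be a configuration with $\rho(X)\le1$, and put
\[
E:=\max_{s\in\mathcal C}|B(w(s))|\,e^{-m\Re\Phi(s)}.
\]
Then $B(x)\lesssim e^{-\eps m}(E+e^{2\beta m})$ for all real $x\ge d$.
\end{proposition}
\begin{proof}
Let $Z:=\int W(dS+d\xi)$, which is finite by~\eqref{W}. By~\eqref{B} and Fubini's theorem, the integrals of $F$ and $F_\sigma$ against $dS-d\xi$ are $O(E)$. So Lemma~\ref{saddle} gives
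\begin{gather}
Z\lesssim E+\int W\,d\xi+\int_{k>k_1}W\,dS,\label{one}\\
\Big|\int_{k>K(\sigma)}e^{-mkw(\sigma)}(dS-d\xi)\Big|\lesssim e^{m\Phi(\sigma)}(E+Z),\label{two}
\end{gather}
where $\sigma$ lies in a fixed compact subset of $(0,1)$.

We first bound $Z$. Up to a constant factor, the maximum in~\eqref{W} is at most the sum over a grid of mesh $1/n$ in $I$. Hence $\int Wd\xi\lesssim e^{\beta m}$, and the last term of~\eqref{one} is $\lesssim\max_{x\in I}J(x)$, where
\[
J(x):=e^{\beta m}x^m\int_{k>k_1}e^{-mkx}dS.
\]
If $x\le1$, then $J(x)\le e^{\beta m}(1+x^mB(x))\le2e^{\beta m}$. If $x>1$, define $\sigma$ by $w(\sigma)=\min(x,e^{-\beta}\pi/2)$. Then $\sigma$ stays in a fixed compact subset of $(0,1)$. For $k>k_1$ we have $kx\ge kw(\sigma)+k_1(x-w(\sigma))$, so~\eqref{two} gives
\[
J(x)\lesssim e^{2\beta m}+\exp\Big(m\big(\beta+\log x-k_1x+P_{k_1}(\sigma)\big)\Big)(E+Z).
\]
Here $\beta+\log x-k_1x\le-\Psi(k_1)$. Since $s_{k_1}=0$, we also have $P_{k_1}(\sigma)\le\Psi(k_1)-c'$ for a fixed $c'>0$. Thus~\eqref{one} becomes $Z\lesssim E+e^{2\beta m}+e^{-c'm}Z$, and so
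\[
Z\lesssim E+e^{2\beta m}.
\]

If $x\ge3/2$, then $e^{-mkx}\le e^{-\eps m}W$ by~\eqref{Psi}, and so $B(x)\le e^{-\eps m}Z$. If $d\le x\le3/2$, write $x=w(\sigma)$ and split the integral in~\eqref{B} at $k=K(\sigma)$. The part with $k>K(\sigma)$ is $\lesssim e^{-\eps m}(E+Z)$ by~\eqref{two}, since $\Phi(\sigma)\le-\eps$. For $k\le K(\sigma)$ we have $s_k\ge\sigma$, and so $\Psi(k)=\Phi(s_k)+kw(s_k)\le-\eps+kx$. This part is therefore at most $e^{-\eps m}Z$.
\end{proof}

\section{Quadruple correlations}\label{quad}
The bound~\eqref{triv} is too weak on the slits, and we now improve it there. In this section, $X$ is a configuration such that
\begin{equation}\label{rows}
\sum_{x'\in X}e^{-\pi y|x-x'|^2}\le3\qquad\text{for every }x\in X.
\end{equation}

\subsection{Counting approximate parallelograms}
For $(x_1,x_2,x_3,x_4)\in X^4$, with indices modulo $4$, put
\[
Q:=\frac12\sum_{j}|x_j-x_{j+1}|^2,\qquad v:=x_1-x_2+x_3-x_4.
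\]
We write $\sum^*$ for $1/N$ times a sum over quadruples modulo simultaneous translation by $\Lambda$. The average of $e^{2\pi i\langle\xi,v\rangle}$ over the direction of $\xi$ is $\Omega(|\xi||v|)$, where $\Omega(r)=\Gamma(m)(\pi r)^{1-m}J_{m-1}(2\pi r)$. Let $\mu:=(m-1)/2$.

\begin{proposition}\label{energy}
For every $\xi\ne0$,
\[
{\sum}^*e^{-\pi yQ}\,\big|\Omega(|\xi||v|)\big|\lesssim1+\Big(\frac{\kappa^6}{ey^5[\xi]}\Big)^{\mu}.
\]
\end{proposition}
\begin{proof}
Let $I_j$ be the segment joining $\frac12(x_{j-1}+x_{j+1})$ to $x_{j-1}+x_{j+1}-x_{j+2}$. Call a quadruple \emph{rigid} if every $x_j$ is within distance $R/\sqrt2$ of $I_j$. This notion is invariant under cyclic shifts of the indices, as are $Q$ and $|v|$.

\emph{Rigid quadruples.} We use $|\Omega|\le1$. The quantity $Q$ is the mean of $|x_1-x_2|^2+|x_2-x_3|^2$ and its shift by two indices. By convexity and symmetry, we may replace $Q$ by the first of these expressions. Given $x_1,x_2,x_3$, the point $x_4$ lies in a union of at most $1+|x_1-x_2|+|x_2-x_3|$ balls of radius $R/\sqrt2+1$. By Lemma~\ref{count}, each of these balls contains $\lesssim1$ points of $X$. So the rigid quadruples contribute
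\[
\lesssim\max_{x\in X}\Big(\sum_{x'\in X}(1+|x-x'|)e^{-\pi y|x-x'|^2}\Big)^2\lesssim1.
\]
The last step uses~\eqref{rows} for $|x-x'|\le n$, and Lemma~\ref{gauss} with $w=1/2$ for the other terms.

\emph{The remaining quadruples.} At the cost of a factor $4$, we may assume that $x_4$ is far from every point of $I_4$. Since $|J_{m-1}|\le1$, Stirling's formula and Euler's integral for $\Gamma(\mu)$ give
\begin{equation}\label{bessel}
|\Omega(|\xi||v|)|\lesssim\big(e^2[\xi][v]\big)^{-\mu}\lesssim\Big(\frac{y}{e[\xi]}\Big)^{\mu}\int_0^\infty(2\tau)^\mu e^{-\pi y\tau|v|^2}\frac{d\tau}{\tau}.
\end{equation}
Completing squares, we find
\[
Q+\tau|v|^2=(1+\tau)|x_4-z_4|^2+\frac{3+4\tau}{4+4\tau}|x_3-z_3|^2+\frac{2+4\tau}{3+4\tau}|x_2-x_1|^2 .
\]
Here $z_3$ depends only on $x_1,x_2,\tau$, and
\[
z_4=\frac{\frac12(x_1+x_3)+\tau(x_1+x_3-x_2)}{1+\tau}\in I_4 .
\]
The product of the three coefficients is $\frac12+\tau$, and the last two are less than $1$. We apply Lemma~\ref{gauss} successively to $x_4$, $x_3$ and $x_2$. By~\eqref{bessel}, the remaining quadruples contribute
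\begin{equation}\label{far}
\lesssim\Big(\frac{y}{e[\xi]}\Big)^{\mu}\Big(\frac\kappa y\Big)^{3m}\int_0^\infty\big(g_1(\tau)^m+g_2(\tau)^m\big)\frac{d\tau}{\tau^{3/2}},
\end{equation}
where
\[
g_1(\tau):=\frac{\sqrt{2\tau}}{\frac12+\tau},\qquad g_2(\tau):=g_1(\tau)\,\frac{y(1+\tau)}{\kappa}\,e^{-y(1+\tau)/\pi}.
\]
Clearly $g_1\le1$. Next,
\[
\log(\kappa g_2)\le g(\tau):=\tfrac12\log(2\tau)+\log(1+\tau)-\log(\tfrac12+\tau)-0.3179(1+\tau).
\]
The function $g$ is concave, because $(\frac12+\tau)^{-2}\le\frac12(\tau^{-2}+(1+\tau)^{-2})$. Also $g(1)<0$, $0<g'(1)<0.02$ and $g'(1.1)<0$. Hence $g<0.002<\log\kappa$, and so $g_2\le1$.

For $m\ge2$, the integral in~\eqref{far} is therefore at most its value at $m=2$, which is finite. Since $3m=6\mu+3$, the proposition follows.
\end{proof}

\subsection{Cancellation on the unit circle}
\begin{proposition}\label{arc}
Suppose that $X$ satisfies~\eqref{rows}. Let $w=ie^{-i\varphi}$ or $w=-ie^{i\varphi}$, where $0<\varphi<\pi/2$ and $\cot(\varphi/2)\ge2.83$. Then
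\[
|B(w)|\lesssim y^{m/2}\big(2\sin(\varphi/2)\big)^{-m}.
\]
\end{proposition}
\begin{proof}
By conjugation, we may take $w=ie^{-i\varphi}$. Then $w=i+1/\omega$, where $\omega=\frac12\cot\frac\varphi2+\frac i2$ and $|\omega|^{-1}=2\sin\frac\varphi2$. Put
\[
p_1:=\frac1y+i,\qquad p_2:=\frac3y-i,\qquad \omega_1:=\frac{p_1p_2}{p_1+p_2}=\frac14\Big(\frac3y+y\Big)+\frac i2 .
\]
The number $\alpha:=\omega-\omega_1$ is real. Since $0.999\le y\le1$, it satisfies
\begin{equation}\label{alpha}
\alpha\ge0.4144>(7/8)^7\kappa^6y^{-5}.
\end{equation}
For $\xi\in\R^n$, define $\phi_\xi$ and $\psi_\xi$ by
\[
\widehat{\phi_\xi}(\eta)=e^{-\pi i|\eta|^2}e^{-\pi|\eta-\xi|^2/p_1},\qquad \widehat{\psi_\xi}(\eta)=e^{-\pi|\eta-\xi|^2/p_2}.
\]
Let $\mathbb E$ denote integration in $\xi$ against the probability density $\alpha^{-m}e^{-\pi|\xi|^2/\alpha}$. Convolution of Gaussians gives
\[
\mathbb E\,\widehat{\phi_\xi}(\eta)\widehat{\psi_\xi}(\eta)=(\omega_1/\omega)^me^{-\pi w|\eta|^2}.
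\]
By unfolding, $\int\widehat{\phi_\xi}\widehat{\psi_\xi}\,dS$ is the integral of $X\phi_\xi\cdot X\check\psi_\xi$ against $dz/N$, where $\check\psi_\xi(x)=\psi_\xi(-x)$. We have $|\psi_\xi(x)|=|p_2|^me^{-3\pi|x|^2/y}$. H\"older's inequality and Lemma~\ref{fourthirds} therefore give
\begin{equation}\label{holder}
\Big|\int e^{-\pi w|\eta|^2}dS(\eta)\Big|\lesssim\Big|\frac{\omega p_2}{\omega_1}\Big|^m\Big(\frac y4\Big)^{3m/4}\,\mathbb E\|X\phi_\xi\|_4 .
\end{equation}

Since $i+1/p_1=1/(y-i)$, the function $\phi_\xi$ equals $(y-i)^me^{-\pi(y-i)|x|^2+2\pi i\langle\xi,x\rangle}$, up to a translation and a constant of modulus one. Expanding the fourth power and unfolding, we obtain
\[
\|X\phi_\xi\|_4^4=|y-i|^{4m}\,{\sum}^*e^{-2\pi i\langle\xi,v\rangle}\int_{\R^n}\exp\Big(-\pi\sum_{j=1}^4\big(y+(-1)^ji\big)|z-x_j|^2\Big)dz .
\]
The integral does not depend on $\xi$. Its phase is $e^{-2\pi i\langle z,v\rangle}$ times a constant. The centroid $\bar x$ of the quadruple satisfies $\sum_j|x_j-\bar x|^2=Q-|v|^2/4$. So the integral has modulus
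\[
(4y)^{-m}\exp\Big(-\pi yQ-\frac\pi4\Big(\frac1y-y\Big)|v|^2\Big)\le(4y)^{-m}e^{-\pi yQ}.
\]
We average over the direction of $\xi$ before taking absolute values. Jensen's inequality and Proposition~\ref{energy} then give
\[
\mathbb E\|X\phi_\xi\|_4\lesssim|y-i|^m(4y)^{-m/4}\Big(1+\Big(\frac{\kappa^6}{ey^5}\Big)^{\mu/4}\mathbb E\big([\xi]^{-\mu/4}\big)\Big).
\]
By Stirling's formula,
\[
\mathbb E\big([\xi]^{-\mu/4}\big)=\Big(\frac m\alpha\Big)^{\mu/4}\frac{\Gamma(m-\mu/4)}{\Gamma(m)}\lesssim\Big(\frac{e\,(7/8)^7}{\alpha}\Big)^{\mu/4}.
\]
Together with~\eqref{alpha}, this shows that $\mathbb E\|X\phi_\xi\|_4\lesssim|y-i|^m(4y)^{-m/4}$.

Finally, $|y-i||p_2|/|\omega_1|=y|p_1+p_2|=4$. So the right side of~\eqref{holder} is $\lesssim y^{m/2}|\omega|^m$. The integral on the left differs from $B(w)$ by $w^{-m}$, which has modulus $1\le y^{m/2}|\omega|^m$.
\end{proof}

\begin{remark}
The theta series $\vartheta(w)=\sum_xe^{-\pi w|x|^2}$ of an even unimodular lattice satisfies $\vartheta(i+1/\omega)=\omega^m\vartheta(\omega)$. The parameters $p_1$ and $p_2$ were chosen to reproduce the factor $|\omega|^m$ in this identity.
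\end{remark}

\section{Comparison with previous bounds}\label{comp}
In our normalization, the linear programming limit corresponds to $e^{o(n)}$ points per unit volume. We now lower this to $O(y^m)$. Fix $d>2/\pi$, and call $X$ \emph{$d$-separated} if $[x-x']\ge d$ for all distinct $x,x'\in X$.

\subsection{Iterating the criterion}
\begin{lemma}\label{step}
There is $\gamma=\gamma(d)>0$ such that the following holds for large $n$. If $X$ is $d$-separated, satisfies~\eqref{rows}, and has $\rho(X)\le y^m$, then $\rho(X)\le e^{-\gamma m}y^m$.
\end{lemma}
\begin{proof}
Comparing the terms of~\eqref{B} one by one gives
\begin{equation}\label{hole}
B(x)\le\Big(\frac dx\,e^{1-d/x}\Big)^mB(d)\le B(d)\qquad(0<x\le d).
\end{equation}
So $\rho(X)=\sup_{x\ge d}B(x)$, and we can apply Proposition~\ref{criterion}. We estimate $|B(w(s))|e^{-m\Re\Phi(s)}$ on each part of $\mathcal C$.

On the right edge, it is at most $e^{(\eps-\beta t^2)m}B(b(t))$, by~\eqref{triv} and~\eqref{right}. For small $|t|$, inequality~\eqref{hole} gives an exponential saving, because $b(0)=2/\pi<d$. For all other $t$, the factor $e^{-\beta t^2m}$ does. So the bound on this edge is $e^{(\eps-2\gamma)m}y^m$ for some fixed $0<\gamma\le10^{-6}$.

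On the top and bottom, the bound is $e^{-m}$, by~\eqref{triv} and~\eqref{top}. On the slits, it is $\lesssim(e^\eps y)^{m/2}$, by Lemma~\ref{phase}(4), Proposition~\ref{arc} and~\eqref{slit}.

Since $e^\eps y=\exp(4\cdot10^{-6})$ and $\beta\le10^{-6}$, we conclude that $E+e^{2\beta m}\lesssim e^{(\eps-2\gamma)m}y^m$. Proposition~\ref{criterion} now gives $\rho(X)\lesssim e^{-2\gamma m}y^m$.
\end{proof}

\begin{proposition}\label{subset}
There is $c_d>0$ such that the following holds for large $n$. From every $d$-separated configuration with $N$ cosets one can select at least $c_dN$ cosets whose union $X'$ satisfies $\rho(X')\le y^m$.
\end{proposition}
\begin{proof}
Suppose that $\rho(X)>y^m$. Dilate $X$ until $\rho=y^m/2$. The dilated set is still $d$-separated. The average over $x$ of the sum in~\eqref{rows} is $1+y^{-m}B(1/y)\le3/2$. Delete the cosets for which this sum exceeds $3$. At least half of the cosets remain, so $\rho$ is at most doubled, and Lemma~\ref{step} applies to what is left. After undoing the dilation, we have a union $X_1$ of at least half of the cosets of $X$ with
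\[
\rho(X_1)\le2e^{-\gamma m}\rho(X).
\]
We repeat this as long as $\rho>y^m$. Initially $\rho\le2^m$ by Lemma~\ref{gauss}, so the number of steps is bounded in terms of $\gamma$.
\end{proof}

\subsection{Improving the bound for spherical codes}
\begin{proof}[Proof of Theorem~\ref{codes}]
Scale a code $A$ with minimal angle at least $\theta$ so that the angle $\theta$ corresponds to $[x-x']=d$. Repeat it periodically along a sufficiently sparse lattice. Proposition~\ref{subset} gives $A'\subset A$ with $|A'|\ge c_d|A|$ and
\[
\frac1{|A'|}\sum_{x,x'\in A'}e^{-\pi y|x-x'|^2}\le1+y^{-m}\rho(X')\le2 .
\]
The Gaussian kernel is positive definite and rotation invariant. So the left side is at least $|A'|$ times the mean of the kernel over the sphere.

Define an acute angle $\chi$ by $\sin^2(\chi/2)=\sin^2(\theta/2)/(yd)$. This is possible because $1/(yd)<1.6$ and $1.6\sin^2(\theta^*/2)<1/2$. The kernel is at least $e^{-m}$ on a cap of angular radius $\chi$, and such a cap has measure $\gtrsim\sin^n\chi$. Therefore, uniformly in $\theta$,
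\[
|A|\lesssim\frac{e^m}{\sin^n\chi}\le\Big(\frac{eyd}{4}\Big)^m\frac{1}{\sin^n(\theta/2)\big(1-1.6\sin^2(\theta/2)\big)^m}.
\]
For $d$ close enough to $2/\pi$, we have $\sqrt{eyd/4}<2^{-0.6046}$. This proves the theorem.
\end{proof}

\subsection{Improving the bound for sphere packings}
\begin{proof}[Proof of Theorem~\ref{packings}]
The densities of periodic packings come arbitrarily close to $\delta_n$; see \cite[Appendix A]{CE}. Scale such a packing so that the diameter of its balls corresponds to $[x]=d$. Each ball then has volume $(md/4)^m/\Gamma(m+1)\le(ed/4)^m$. By Proposition~\ref{subset}, there are at most $y^m/c_d$ centers per unit volume. Hence $\delta_n\le c_d^{-1}(eyd/4)^m$ for large $n$. Take $n$th roots, let $n\to\infty$, and then let $d\downarrow2/\pi$.
\end{proof}

\begin{remark}
We do not claim that the exponent is optimal, even for this method. The size of $\eps$ is limited by the length of the arcs in Proposition~\ref{arc}, through the condition $2\eps\zeta_0^2<0.81$. The factor $1-1.6\sin^2(\theta/2)$ in Theorem~\ref{codes} is the cost of treating a code as a subset of Euclidean space, and we have not been able to remove it.
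\end{remark}

\section{Numerics}\label{num}
The proofs use only values of elementary functions at finitely many points. Table~\ref{values} lists those for which the margin is small. In it, $q_0=e^{-\pi t_0}=0.014166\ldots$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l|l}
Used in & Quantity & Value & Needed\\ \hline
Lemma \ref{count} & right side of \eqref{mono} at $t=0.42$ & $1.009\ldots$ & $>1$\\
 & $2H(0.42)$ & $0.40779\ldots$ & $<0.4079$\\
 & $\mathcal N(r_1)$ & $0.40796\ldots$ & $>0.4079$\\ \hline
Lemma \ref{phase} & $\frac\pi2q_0(1+4t_0^2)$ & $0.1856\ldots$ & $<0.19$\\
 & $(2t_0+q_0)/(1-2t_0q_0)$ & $2.8329\ldots$ & $>2.83$\\ \hline
Inequality \eqref{slit} & $2\eps\zeta_0^2$ & $0.8075\ldots$ & $<0.81$\\ \hline
Lemma \ref{K} & $(8/\pi-2)^2-2/3+4/\pi^2$ & $0.037\ldots$ & $>0$\\ \hline
Proposition \ref{energy} & $g(1)$ & $-0.0015\ldots$ & $<0$\\
 & $g'(1)$ & $0.0154\ldots$ & in $(0,0.02)$\\
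 & $g'(1.1)$ & $-0.0121\ldots$ & $<0$\\ \hline
Inequality \eqref{alpha} & $1.415-\frac14(3/0.999+0.999)$ & $0.41449\ldots$ & $>0.4144$\\
 & $(7/8)^7\kappa^6/0.999^5$ & $0.41399\ldots$ & $<0.4144$\\ \hline
Main theorems & $\frac12\log_2(2\pi/ey)$ & $0.604631\ldots$ & $>0.6046$
\end{tabular}
\medskip
\caption{Numerical values used in the proofs.}\label{values}
\end{table}

\end{document}
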